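\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\begin{document}

\title{The volume of the Ceresa normal function\\ in genus three is irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note shows that the intersection numbers attached to normal functions need not be rational. A normal function on a quasi-projective manifold $S$ of dimension $d$ pulls back the Poincar\'e bundle with its canonical metric. The curvature is a semipositive form $\beta$, the \textit{Betti form}. Is the volume $\int_S\beta^d$ a rational number?

It is when $S$ is compact. Over a curve it is a geometric height, and again rational; see \cite[\S3]{CDMZ} for elliptic schemes and \cite[Thm.~D]{dJS} for the Ceresa cycle. Burgos Gil, Kramer and K\"uhn \cite{BKK} found that on the universal elliptic curve the singularities of the metric contribute to the self-intersection, but their answer too is rational. A central example is the Ceresa normal function on $\M_g$, $g\geq3$. Hain \cite{H2} and Gao and Zhang \cite{GZ} proved that its volume is positive. Gao and Zhang also identified it, up to a rational factor, with the volume of the Gross--Schoen adelic line bundle, which Dong \cite{Do} has shown to be geometrically nef. Irrational volumes are known for specially constructed big divisors \cite{KLM}, but to our knowledge the question has remained open for normal functions.

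The answer is no, already on $\M_3$. We first recall how the metric degenerates, and express the volume through convex regions attached to the boundary strata. In Theorem \ref{main} we then find that the volume is a rational number minus $\frac{36352}{595595}\zeta(3)$. We do not compute the rational term. The number $\zeta(3)$ comes from the union of four lines in the plane, as the Feynman period of its dual graph. Finally, Theorem \ref{surface} gives a section of an abelian scheme over a surface whose volume is transcendental.

Throughout, $\equiv$ denotes congruence of real numbers modulo $\Q$, and $(a)_n=a(a+1)\cdots(a+n-1)$.

\section{The Hain--Reed bundle}

Let $\mathcal B$ be the hermitian line bundle on the stack $\M_3$ that Hain and Reed \cite{HR} attach to the Ceresa cycle. It is isomorphic to $28\lambda$, where $\lambda$ is the determinant of the Hodge bundle, and its Chern form $\beta$ is semipositive \cite{H1}.

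By \cite{Lo} there is a smooth projective variety $X$ with a finite map onto $\overline{\M}_3$, \'etale over $\M_3$, whose boundary $D$ has normal crossings. At a point over a curve with dual graph $\Gamma$, the branches $z_e=0$ of $D$ correspond to the edges of $\Gamma$, and the smoothing parameters of the nodes are powers $z_e^{n_e}$. Put $U=X-D$, and extend $\mathcal B$ to $X$ as
\[
L=28\lambda-3\delta_0-8\delta_1 .
\]
A \textit{weight} of the metric is a function $\varphi=-\log\|s\|$, with $s$ a local generator of $L$. Thus $\beta=dd^c\varphi$ on $U$.

The \textit{height jump} \cite{H1,BP,dJS} is the homogeneous function of the edge lengths
\[
j_\Gamma=28\lambda(\Gamma)-3\delta_0(\Gamma)-8\delta_1(\Gamma).
\]
Here $\lambda(\Gamma)$ is Zhang's invariant, $\delta_1(\Gamma)$ is the total length of the bridges, and $\delta_0(\Gamma)$ is that of the other edges. We use three known results.

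1) Take a disc in $X$, with coordinate $t$, meeting $D$ only at $t=0$, and give each edge of $\Gamma$ the order of its smoothing parameter as length. Then $\varphi=j_\Gamma\log|t|+O(1)$ on the disc (\cite[Thm.~C]{dJS} with \cite[Thm.~1.4]{dJ}).

2) Up to a constant factor in the metric, $\frac34\mathcal B$ is the complex part of the Gross--Schoen adelic line bundle (\cite[\S3.3]{Y} with \cite[Thm.~1.4]{dJ}). By the definition of an adelic line bundle \cite{YZ}, this has the following consequence. For each $\varepsilon>0$ there are a modification $X'\to X$, isomorphic over $U$, and a $\Q$-Cartier divisor $E$ supported over $D$, such that locally on $X'$
\[
\bigl|\varphi-\log|f_E|\bigr|\leq-\varepsilon\log|f_D|+O(1).
\]
Here $f_E$ and $f_D$ are local equations.

3) Cinkir \cite{Ci} has computed $\lambda(\Gamma)$ for every graph of genus three. The function $j_\Gamma$ does not depend on the lengths of the bridges, and contracting an edge amounts to setting its length to zero. Let $\Gamma_0$ be the square with two opposite sides $x_1,x_2$, the other two sides being doubled into $x_3,x_4$ and $x_5,x_6$. Every stable graph other than the complete graph $K_4$ becomes a contraction of $\Gamma_0$ once its bridges are contracted. Cinkir's formulas for $\Gamma_0$ and $K_4$ (his types XIII and XIV) read
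\[
j_{\Gamma_0}=\frac{(x_1+x_2)r+4x_1x_2}{x_1+x_2+r},\quad
r=\frac{x_3x_4}{x_3+x_4}+\frac{x_5x_6}{x_5+x_6},\qquad
j_{K_4}=\frac AC .
\]
Here $C$ is the sum, over the $16$ spanning trees of $K_4$, of the product of the three lengths outside the tree. The polynomial $A$ is the sum, over the $12$ pairs of adjacent edges, of the product of the other four lengths.

We need both formulas in another form. The first is
\begin{equation}\label{min}
j_{\Gamma_0}=\min_{t\in\R^3}\bigl[x_1(1-t_1)^2+x_2(1+t_1)^2+x_3t_2^2+x_4(t_1-t_2)^2+x_5t_3^2+x_6(t_1-t_3)^2\bigr].
\end{equation}
At the minimum $|t_1|\leq1$, and $t_2,t_3$ lie between $0$ and $t_1$. So the partial derivatives of $j_{\Gamma_0}$ lie in $[0,4]$.

For the second, number the vertices of $K_4$ by $0,1,2,3$. Let $\sigma_i$ be the product of the lengths of the three edges that avoid $i$. For an edge $e$ with opposite edge $e'$, let $\pi_e=\pi_{e'}$ be the third elementary symmetric function of the other four lengths, and abbreviate $\pi_{0m}$ to $\pi_m$. In the seven variables $\sigma,\pi$ define
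\[
T=\sum_{i=0}^3\sigma_i+\sum_{m=1}^3\pi_m,\qquad
y_{il}=(\sigma_i+\sigma_l+\pi_{il})^2-4\sigma_i\sigma_l .
\]
Then $C=T(\sigma(x),\pi(x))$. Let $A_i$ be the product of the three lengths at $i$ times the sum of the other three, so that $A=\sum A_i$. Expanding gives
\[
x_{il}(\sigma_i+\sigma_l+\pi_{il})=A_i+A_l,\qquad \sum_{l\neq i}x_{il}\sigma_l=A_i .
\]
Hence at the point $(\sigma(x),\pi(x))$ of $\R^7$ we have
\begin{equation}\label{crit}
\sum\nolimits_e x_e\,dy_e=2A\,dT .
\end{equation}
Euler's relation gives $\sum x_ey_e=AC$, that is, $j_{K_4}=\sum x_ey_e/T^2$. By (\ref{crit}) we also have $\sum x_e\,d(y_e/T^2)=0$. Therefore
\begin{equation}\label{grad}
\partial j_{K_4}/\partial x_e=y_e/T^2\in[0,1].
\end{equation}

\section{Newton regions}

For the moment let $X$ be any smooth projective variety of dimension $d$, let $D$ be a normal crossings divisor, and let $L$ be a line bundle with a smooth metric of curvature $\beta\geq0$ over $U=X-D$. At $p\in D$ with branches $z_1,\dots,z_r$, put $x_i=-\log|z_i|$ and $|x|=\sum x_i$. Call the metric \textit{conical} if there are a positive integer $M$ and functions $j_p$ on $\R_{\geq0}^r$, homogeneous of degree one, with
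\[
0\leq j_p(x')-j_p(x)\leq M|x'-x|\quad\text{whenever all }x'_i\geq x_i,
\]
and such that near $p$, for every $\varepsilon>0$,
\[
|\varphi+j_p(x)|\leq\varepsilon|x|+O(1).
\]
The functions at points near $p$ are then the restrictions of $j_p$ to faces. The average of $\varphi$ over the torus $|z_i|=e^{-x_i}$ is convex in $x$, so $j_p$ is concave. Define the \textit{Newton region}
\[
K_p=\{a\in\R^r:\langle a,x\rangle\geq j_p(x)\text{ for all }x\in\R^r_{\geq0}\}.
\]
Then $j_p(x)$ is the minimum of $\langle a,x\rangle$ over $K_p\cap[0,M]^r$. Moreover $K_p$ is a cylinder beyond $M$: when $a_i\geq M$, the point $a$ lies in $K_p$ exactly when its other coordinates lie in the Newton region of the face $x_i=0$.

Let $X^{(r)}$ be the smooth projective variety of points of $X$ together with an ordered $r$-tuple of distinct branches of $D$. A component $Z$ of $X^{(r)}$ carries the normal bundles $\nu_1,\dots,\nu_r$ of these branches, and has a Newton region $K_Z$ at its general point. The next lemma is an explicit case of the Chern--Weil theory of \cite{BKK,BBHJ}. It is close to Aluffi's formula for Segre classes \cite{Al}.

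\begin{lemma}\label{mass}
For a conical metric,
\[
\int_U\beta^d=\sum_{r=0}^d\binom dr\sum_{Z\subseteq X^{(r)}}\int_{K_Z\cap[0,M]^r}\Bigl(L-MD+\sum_i(M-a_i)\nu_i\Bigr)^{d-r}\cdot Z\;da .
\]
\end{lemma}

\begin{proof}
Call the right side $F(L,K)$. First take any compatible system of regions $K_p$ that are rational polyhedra. For $n$ sufficiently divisible, the monomials $z^a$ with $a\in nK_p$ generate an ideal sheaf $\mathcal I_n\supseteq\OO(-nMD)$. On its normalized blow-up it becomes $\OO(-nE)$, for a $\Q$-divisor $E$ independent of $n$, and
\[
(L-E)^d=\lim d!\,n^{-d}\chi(nL\otimes\mathcal I_n).
\]
Filter $\OO_X$ by giving the monomial $z^a$, $0\leq a_i\leq nM$, the level $\sum(nM-a_i)$. Locally the graded sheaf is a direct sum indexed by $a$. The summand for $a$ is the line bundle $-nMD+\sum(nM-a_i)\nu_i$ on the intersection of the $r$ branches with $a_i<nM$. It belongs to $\mathcal I_n$ exactly when these $a_i$ form a point of $nK_Z$. Ordering the branches counts each summand $r!$ times. So Riemann--Roch expresses $d!\,n^{-d}\chi(nL\otimes\mathcal I_n)$, up to $o(1)$, as a Riemann sum for $F(L,K)$. Hence $(L-E)^d=F(L,K)$.

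In general let $K^{(k)}_p$ be the convex hull of $K_p\cap\frac1k\mathbb Z^r$, with divisor $E_k$ and concave function $j^{(k)}_p$. Then $j_p\leq j_p^{(k)}\leq j_p+|x|/k$, and $F(L,K^{(k)})\to F(L,K)$.

Change each $x_i$ by a smooth function so that it is nonnegative and vanishes outside a thin tube around its branch. This can be done consistently on an immersed tubular neighborhood of $X^{(1)}$. Then $|x|$ and $\psi_k=-j^{(k)}(x)$ are global functions on $U$. Locally $\psi_k$ is a maximum of functions $-\sum a_ix_i$ with $0\leq a_i\leq M$. So there is a K\"ahler form $\omega$, in an ample class $H$, such that $-|x|$ and all the $\psi_k$ are $\omega$-plurisubharmonic.

Let $\psi$ be the difference between $\varphi$ and the weight of a smooth metric on $L$, so that $\beta=\theta+dd^c\psi$ with $\theta$ smooth on $X$. Since $\psi\leq\varepsilon|x|+O(1)$ for all $\varepsilon>0$, it extends to a $\theta$-plurisubharmonic function on $X$. With $\varepsilon=2/k$ we have
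\[
\psi-\varepsilon|x|\leq\psi_k+O(1),\qquad \psi_k-\varepsilon|x|\leq\psi+O(1).
\]
Of two potentials in the same class that are locally bounded on $U$, the less singular has the larger Monge--Amp\`ere mass on $U$ \cite[Thm.~1.16]{BEGZ}. The mass of $\psi_k$ is an intersection number, because $\psi_k=\log|f_{E_k}|+O(1)$. For $t$ large, independently of $k$, we get
\begin{gather*}
\int_U(\beta+t\omega)^d\leq(L+(t+\varepsilon)H-E_k)^d,\\
(L+tH-E_k)^d\leq\int_U(\beta+(t+\varepsilon)\omega)^d .
\end{gather*}
Letting $k\to\infty$ gives $\int_U(\beta+t\omega)^d=F(L+tH,K)$. Both sides are polynomials in $t$, so we may put $t=0$.
\end{proof}

\begin{lemma}\label{conical}
The Hain--Reed metric is conical, with $j_p(x)=j_\Gamma((n_ex_e)_e)$ and $M=4\max n_e$.
\end{lemma}

\begin{proof}
The bounds on $j_p$ follow from (\ref{min}) and (\ref{grad}). Given $\varepsilon$, take $E$ as in 2), and a rational piecewise linear function $j'$ with $|j'-j_p|\leq\varepsilon|x|$. It defines a $\Q$-divisor $E'$ on a toric modification of a neighborhood of $p$, with $\log|f_{E'}|=-j'(x)+O(1)$. By 1) and 2), the orders of $E$ and $E'$ along any disc differ by at most $2\varepsilon$ times the order of $D$. Apply this to discs transverse to the boundary components of a common resolution. We get $-2\varepsilon D\leq E-E'\leq2\varepsilon D$ there. Hence $|\varphi+j_p(x)|\leq4\varepsilon|x|+O(1)$.
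\end{proof}

Our main result can now be stated. The integral is taken over the stack.

\begin{theorem}\label{main}
The Chern form of the Hain--Reed bundle satisfies
\[
\int_{\M_3}\beta^6\equiv-\frac{36352}{595595}\,\zeta(3).
\]
In particular this number is irrational, and so is the volume of the Gross--Schoen adelic line bundle in genus three.
\end{theorem}

The second sentence follows from the first, by Ap\'ery's theorem \cite{Ap} and the volume identity of \cite{GZ}. That identity expresses the volume as the integral of the sixth power of a positive rational multiple of $\beta$ over a finite \'etale cover of $\M_3$.

\section{Proof of the theorem}

Let $K_\Gamma$ be the Newton region of $j_\Gamma$. Consider the set of points $a$ whose six coordinates dominate the six squares in (\ref{min}) for some $t$. In the coordinates $\sqrt{a_e}$ it is a projection of a rational polyhedron, and so is a rational polyhedron. In the coordinates $a_e$ it is closed and convex, so by (\ref{min}) it equals $K_{\Gamma_0}$. Contracting an edge projects the Newton region, and adding a bridge multiplies it by a half-line. Thus \textit{for every $\Gamma\neq K_4$, the region $K_\Gamma$ is a rational polyhedron in the coordinates $\sqrt{a_e}$.}

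For such $\Gamma$, a polynomial with rational coefficients has a rational integral over $K_\Gamma\cap[0,4]^r$. Since all the regions are cylinders beyond $4$, the same holds for any larger box with rational sides. So in Lemma \ref{mass} every term is rational, except those from the points over the curve with dual graph $K_4$. That curve has $24$ automorphisms, so the sum of $\prod n_e$ over these points is $\deg(X/\overline{\M}_3)/24$. Each point has $6!$ orderings of its branches. Writing $K$ and $j$ for the region and the jump of $K_4$, we obtain
\begin{equation}\label{red}
\int_{\M_3}\beta^6\equiv30\vol(K\cap[0,4]^6).
\end{equation}

We compute this volume by means of the quadratic map $y$, restricted to the hyperplane $T=1$. That hyperplane carries the measure $d\sigma\,d\pi/dT$. Put $\rho_i=\sqrt{\sigma_i}$, $\rho=\rho_0\rho_1\rho_2\rho_3$, and
\begin{gather*}
u_1=\rho_0\rho_1+\rho_2\rho_3,\qquad u_2=\rho_0\rho_2+\rho_1\rho_3,\qquad u_3=\rho_0\rho_3+\rho_1\rho_2,\\
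P=\begin{pmatrix}\pi_1&-u_3&-u_2\\-u_3&\pi_2&-u_1\\-u_2&-u_1&\pi_3\end{pmatrix},\qquad Q=\det P .
\end{gather*}
Inside $\{T=1,\ \sigma_i>0\}$, let $\Omega$ be the set where $P$ is positive definite, and let $\Sigma$ be the set where $P$ is positive semidefinite and singular.

The map $x\mapsto(\sigma(x),\pi(x))$ is a bijection from $\{x_e>0,\ C=1\}$ onto $\Sigma$. Indeed, by Perron--Frobenius, $P$ is positive semidefinite and singular exactly when it kills a positive vector $q$, which is then unique up to scale. Given $x$, take for $q_m^2$ the product of $x_{0m}$ and the opposite length. Given $q$, scale it so that $(q_1q_2q_3)^2=\rho$, and recover $x$ from
\[
x_e=\frac{\rho_i\rho_l\,q_m}{q_1q_2q_3},\qquad e'=\{i,l\},\quad\{0,m\}\in\{e,e'\}.
\]

For integers $k,n\geq0$ put
\[
I(k,n)=\int_\Omega Q^k\rho^n\,\frac{d\rho_0\cdots d\rho_3\,d\pi}{dT}.
\]

\begin{lemma}\label{fold}
$\vol(K\cap[0,4]^6)\equiv-2^{13}\bigl(I(2,1)+4I(1,2)\bigr)$.
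\end{lemma}

\begin{proof}
The Jacobian of $y$ along the level sets of $T$ is a homogeneous sextic in $\sigma,\pi$. By (\ref{crit}) it vanishes on $\Sigma$. As a polynomial in the $\rho_i$ and $\pi_m$ it is therefore divisible by the irreducible polynomial $Q$. It is even in $\rho_0$, and changing the sign of $\rho_0$ turns $Q$ into $Q+4\rho T$. So it is a constant multiple of $Q(Q+4\rho T)$. At $\sigma=0$ we have $dy_{il}=2\pi_{il}\,d(\sigma_i+\sigma_l+\pi_{il})$, and these six linear forms together with $T$ have determinant $\pm8$. Hence on $\Omega$
\[
|\mathrm{Jac}\,y|=512\,Q(Q+4\rho)>0 .
\]
Let $\mult(a)$ be the number of preimages of $a$ in $\Omega$. Since $y(\Omega)\subseteq[0,1]^6$ and $d\sigma=16\rho\,d\rho_0\cdots d\rho_3$, the integral of $\mult$ over $[0,4]^6$ is $2^{13}(I(2,1)+4I(1,2))$. It remains to show that $\mult+1_K$ has a rational integral over this box.

Call a \textit{wall} a rational affine hyperplane in the coordinates $\sqrt{a_e}$. By (\ref{grad}), the set $y(\Sigma)$ consists of the points of $\partial K$ that have a strictly positive inner normal. Any other point of $\partial K$ projects to the boundary of some $K_{K_4/e}$, and so lies on one of finitely many walls. The points of $\partial\Omega$ outside $\Sigma$ have some $\sigma_i=0$, and they map into the wall $\sum_{l\neq i}\sqrt{a_{il}}=1$. Thus $\mult+1_K$ is locally constant away from $y(\Sigma)$ and finitely many walls.

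We claim that it does not jump across $y(\Sigma)$. All the sets involved are semialgebraic, so it is enough to consider a general point $a$ of a five-dimensional stratum of $y(\Sigma)$, off the walls. There $\partial K$ is smooth. Its normal $x$ is unique, and so $a$ has a single preimage $v$ in $\Sigma$. By Sard's theorem $y|_\Sigma$ is an immersion at $v$. The Jacobian vanishes simply along $\Sigma$, so $y$ has a fold at $v$. Thus a neighborhood of $v$ maps onto one side of $\partial K$, and its part in $\Omega$ covers that side once.

To find which side, add $3\varepsilon$ to every $\sigma_i$ and $-4\varepsilon$ to every $\pi_m$. This preserves $T$. By (\ref{crit}) it changes $\langle x,y\rangle$ from $j(x)$ to $j(x)-32\varepsilon^2|x|$. So the side is the exterior of $K$. On leaving $K$, then, $\mult$ rises by one and $1_K$ falls by one, as claimed.

Therefore $\mult+1_K$ is almost everywhere a constant integer on each chamber cut out by the walls. Each chamber meets the box in a set of rational volume.
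\end{proof}

Next we separate the variables in $I(k,n)$. We also allow $k=-1$, with the convention that $Q^{-1}$ on $\Omega$ stands for the measure $\delta(Q)$ on $\Sigma$, and that the beta function $B(\frac12,k+1)$ stands for $1$. Put
\begin{gather*}
\ell=k+n+1,\qquad N=\ell+n+1,\qquad e_r=\frac{(\frac12)_r(\frac12)_{\ell-r}}{r!\,(\ell-r)!},\\
g(i)=\frac{(i+1)_\ell}{(i+\frac12)_{\ell+1}}=\sum_{r=0}^\ell\frac{e_r}{i+r+\frac12},\\
c(z)=(-1)^{k+1}\bigl((\tfrac12)_{k+1}\bigr)^2\frac{(z+1)_N}{(z-k-\frac12)_{N+2k+3}},\\
J_0(z)=\sum_{i=0}^\infty\frac{g(i)}{i+z+\ell+\frac32},\qquad J(z)=\sum_{p=0}^n(-1)^p\binom npJ_0(z+p).
\end{gather*}

\begin{lemma}\label{series}
Let $S(k,n)=\sum_{z=0}^\infty c(z)J(z)^2$. Then
\[
I(k,n)=\frac{B(\frac12,k+1)}{2^{2k+1}16^{n+1}}\,S(k,n),\qquad\text{and}\qquad S(-1,0)=6\zeta(3).
\]
\end{lemma}

\begin{proof}
Put $s=\pi_1$, and write the Schur complement of this entry of $P$ as
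\[
\begin{pmatrix}\mu+w&-v\\-v&\mu-w\end{pmatrix},\qquad v=u_1+u_2u_3/s .
\]
Then $Q=s(\mu^2-v^2-w^2)$ and $d\pi_2\,d\pi_3/dT=dw$. Integrating $Q^k$ over $w$ gives $B(\frac12,k+1)\,s^k(\mu^2-v^2)^{k+1/2}$. Now set
\[
\xi,\xi'=(\rho_0\pm\rho_1)^2/s,\qquad\eta,\eta'=(\rho_2\pm\rho_3)^2/s,
\]
and $W=(1+\xi)(1+\eta)$, $W'=(1+\xi')(1+\eta')$. Since $u_2\pm u_3=(\rho_0\pm\rho_1)(\rho_2\pm\rho_3)$, the equation $T=1$ gives
\[
2(\mu-v)=1-sW,\qquad2(\mu+v)=1-sW' .
\]
Also $\rho=s^2(\xi-\xi')(\eta-\eta')/16$. The substitution is four-to-one onto $\xi>\xi'>0$, $\eta>\eta'>0$, and it pushes $d\rho_0\cdots d\rho_3$ forward to
\[
\frac{s^2\,d\xi\,d\xi'\,d\eta\,d\eta'}{16\sqrt{\xi\xi'\eta\eta'}}.
\]
This accounts for the constant in the lemma. By the binomial series, the integral over $s$ is
\[
\int_0^{1/W}s^N\bigl((1-sW)(1-sW')\bigr)^{k+1/2}ds=\sum_{z=0}^\infty c(z)\frac{W'^{\,z}}{W^{z+N+1}} .
\]
The terms are eventually of one sign, so we may integrate them one at a time. Each gives $c(z)$ times the square of
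\begin{multline*}
\int_{\xi>\xi'>0}\frac{(\xi-\xi')^n(1+\xi')^z}{(1+\xi)^{z+N+1}}\frac{d\xi\,d\xi'}{\sqrt{\xi\xi'}}\\
=\int_0^1(1-t)^nt^{z+\ell+1/2}\int_0^1\frac{u^\ell\,du}{\sqrt{(1-u)(1-tu)}}\,dt ,
\end{multline*}
where $1+\xi'=1/u$ and $1+\xi=1/(tu)$. The inner integral is $\sum g(i)t^i$, so the whole is $J(z)$. This proves the first formula.

On the cone over $\Sigma$, the equations $Pq=0$ express $\pi$ in terms of $q$ and the $\rho_i$. The Jacobian of $(\pi_1,\pi_2)$ with respect to $\log(q_1/q_3)$ and $\log(q_2/q_3)$ is $\pi_1\pi_2-u_3^2=\partial Q/\partial\pi_3$. The monomial map $x\mapsto(\rho_0,\dots,\rho_3,q_1/q_3,q_2/q_3)$ has an exponent matrix of determinant $\pm\frac38$, and $\rho=\prod x_e$. Hence
\[
\delta(Q)\,d\rho_0\cdots d\rho_3\,d\pi=\tfrac38\,dx .
\]
It follows that
\[
S(-1,0)=8I(-1,0)=3\int_{C=1}\frac{dx}{dC}=\int_{\R_{>0}^5}\frac{dx_1\cdots dx_5}{C(x_1,\dots,x_5,1)^2}.
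\]
This is the classical Feynman period of $K_4$, the wheel with three spokes, whose value is $6\zeta(3)$ (see \cite{BEK}).
\end{proof}

We now reduce every $S(k,n)$ to $S(-1,0)$ by telescoping in a difference ring, a method that goes back to Karr \cite{Ka}.

\begin{lemma}\label{sum}
Define $b_v$ by $\sum b_vt^v=(1-t)^n\sum e_rt^r$. Then
\[
S(k,n)\equiv\frac32\,\zeta(3)\sum_{v+v'=N-1}\frac{b_v^2\;v!\,v'!}{(k+\frac32)_{v+1}(k+\frac32)_{v'+1}} .
\]
\end{lemma}

\begin{proof}
A half-integer will mean a point of $\frac12+\mathbb Z$. Let $\Delta F(z)=F(z+1)-F(z)$, and put
\[
h=\frac1{2z+1},\qquad G(z)=\sum_{i=0}^\infty\Bigl(\frac1{2i+1}-\frac1{2i+2z+1}\Bigr).
\]
Then $\Delta G=h$, $G(0)=0$, and $G(-r)=G(r)\in\Q$ for integers $r$. The poles of $G$ are the negative half-integers, each with residue $-\frac12$. We work in the polynomial ring $\Q(z)[G]$. Partial fractions give
\[
J_0(z)=2\sum_re_r\frac{G(z+\ell+1)-G(r)}{z+\ell+1-r}.
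\]
The coefficient of $G$ in $J_0$ is $R_0(z)=-2g(-z-\ell-\frac32)$, which vanishes at the half-integers from $-\ell-\frac12$ to $-\frac32$. The coefficient of $G$ in $J$ is
\[
R(z)=\sum_p(-1)^p\binom npR_0(z+p)=2\sum_{v=0}^{N-1}\frac{b_v}{z+1+v}.
\]
Let $\alpha_v$ be the residue of $cR^2$ at $z_v=-1-v$, and let $\alpha=\sum\alpha_v$. Since $c$ has a simple zero at $z_v$, we find, with $v'=N-1-v$,
\[
\alpha_v=4b_v^2c'(z_v)=-\frac{4b_v^2\;v!\,v'!}{(k+\frac32)_{v+1}(k+\frac32)_{v'+1}} .
\]
So we must prove that $S(k,n)\equiv-\frac38\alpha\zeta(3)$. Put $f=cJ^2$. Write $\sim$ for congruence modulo the elements $\Delta(\gamma G^3+F)$, where $\gamma\in\Q$ and $F$ has degree at most two in $G$.

\textit{i) A normal form.} As $J$ is holomorphic at $z_v$, it is the sum of $R\,(G-G(z_v))$ and a rational function regular at $z_v$. Also $G(z-z_v)$ is the sum of $G-G(z_v)$ and a rational function vanishing at $z_v$. Consequently, in
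\[
f-\sum\nolimits_v\alpha_v\,G(z-z_v)^2/(z-z_v),
\]
the coefficient of $G^i$ has poles only at half-integers. These poles have order at most $3-i$, and the coefficient vanishes at infinity. By descending induction on $i$, such an element is a rational combination of integer shifts of the $G^ih^r$ with $r\geq1$ and $i+r\leq3$. Using $\Delta G^3$, $\Delta G^2$ and $\Delta G$ we remove $G^2h$, $Gh$ and $h$. Thus
\[
f\sim\alpha G^2/z+(\text{a rational combination of }Gh^2,\ h^2,\ h^3).
\]

\textit{ii) A reflection.} Let $\iota$ be the automorphism of $\Q(z)[G]$ that sends $z$ to $-z$ and fixes $G$. It sends $G(z+1)$ to $G(z-1)$, so it reverses shifts and respects $\sim$. Since $e_r=e_{\ell-r}$, the sum $J_0(z)+(\iota J_0)(z+\ell+2)$ equals
\[
R_0(z)\bigl(G(z+\ell+1)-G(z+1)\bigr)-2\sum_re_r\frac{G(r)-G(\ell-r)}{z+\ell+1-r}.
\]
This is a rational function vanishing at infinity. Its poles at half-integers are cancelled by the zeros of $R_0$, and its residues at integers vanish because $G(r-\ell)=G(\ell-r)$. So it is zero, and
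\[
(\iota J)(z+N+1)=(-1)^{n+1}J(z).
\]
As $c(-z-N-1)=-c(z)$, we get $f\sim-\iota f$, and so $f\sim\frac12(f-\iota f)$. Now $\iota(G^2/z)=-G^2/z$, while
\[
\iota h^2\sim h^2,\qquad\iota h^3\sim-h^3,\qquad\iota(Gh^2)\sim Gh^2+h^3 .
\]
Hence there are $\kappa,\gamma\in\Q$, and $F$ of degree at most two in $G$, with
\begin{equation}\label{normal}
f=\alpha G^2/z+\kappa h^3+\Delta(\gamma G^3+F).
\end{equation}

\textit{iii) The constants.} In (\ref{normal}) take the coefficient of $G^2$, and sum its residues over the half-integers. Since $cR^2=O(z^{-2})$, the left side gives $-\alpha$. The right side gives $\frac32\gamma$. So $\gamma=-\frac23\alpha$.

Next regard (\ref{normal}) as an identity of meromorphic functions, and sum the coefficients of the triple poles at the half-integers. The term $\Delta F$ contributes nothing, since $F$ has at most double poles far from the origin. So the right side gives $(\kappa+\gamma)/8$.

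On the left, $J$ has poles only at half-integers $z\leq-\ell-\frac32$. They are simple, with residue $-R(z)/2$, because $g$ vanishes at $-1,\dots,-\ell$ and $n\leq\ell$. So the left side gives one quarter of the sum of the residues of $cR^2$ at these points. The reflection $z\mapsto-z-N-1$ preserves the residues of $cR^2$, and carries these points to the half-integers $z\geq-n-\frac12$. At the remaining half-integers $R$ vanishes. Hence the left side gives $\frac14\cdot\frac12(-\alpha)$. It follows that $\kappa=-\frac13\alpha$.

\textit{iv) Summation.} Let $f_0$ be the summand for $(k,n)=(-1,0)$, where $\alpha=-16$. Since $\kappa$ and $\gamma$ are universal multiples of $\alpha$, formula (\ref{normal}) gives
\[
f+\tfrac{\alpha}{16}f_0=\Delta F_1,\qquad F_1\in\Q(z)[G].
\]
Both series converge, so $F_1$ has a finite limit along the positive integers. Since $G(z)$ grows like $\frac12\log z$, the terms of $F_1$ that contain $G$ must tend to zero. The limit is therefore the value at infinity of an element of $\Q(z)$, and is rational. The values of $f$ and $f_0$ at nonnegative integers, and of $F_1$ at large integers, are rational too. Thus
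\[
S(k,n)\equiv-\tfrac\alpha{16}S(-1,0)=-\tfrac38\alpha\zeta(3).\qedhere
\]
\end{proof}

By (\ref{red}) and Lemmas \ref{fold} and \ref{series},
\[
\int_{\M_3}\beta^6\equiv-32\,S(2,1)-40\,S(1,2).
\]
The sum in Lemma \ref{sum} is positive, so irrationality follows with no further computation. For the exact coefficient, note that $\ell=4$ in both cases, and that
\[
128\sum e_rt^r=35+20t+18t^2+20t^3+35t^4 .
\]
So the numbers $128\,b_v$ are $35,-15,-2,2,15,-35$ in the first case, and $35,-50,13,4,13,-50,35$ in the second. This gives
\[
S(2,1)\equiv\frac{208}{907137}\zeta(3),\qquad S(1,2)\equiv\frac{395776}{294819525}\zeta(3),
\]
and Theorem \ref{main} follows.

\section{Relationship with Betti maps of abelian schemes}

A section of an elliptic scheme has real \textit{Betti coordinates} $b_1,b_2$ with respect to a local oriented basis of periods. They are rational exactly at its torsion values. Corvaja, Demeio, Masser and Zannier \cite[\S3]{CDMZ} show that over a curve $\int db_1\wedge db_2$ is rational. Lemma \ref{mass} shows that the analogous statement fails in the next dimension.

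Let $t(u,v)=u+u^{-1}+v+v^{-1}$. Let $Y$ be the toric surface with the eight rays $(\pm1,0)$, $(0,\pm1)$, $(\pm1,\pm1)$. The pencil $t$ has four base points on $Y$, none of them torus-fixed. Blowing them up gives a semistable elliptic surface $\mathcal E$, and we take one of the exceptional curves as zero section. The fiber at infinity is the toric boundary, of type $I_8$. The other singular fibers lie over $0$ and $\pm4$, and their nodes are the points $(\pm1,\pm1)$.

Put $\tau(u,v)=(2uv,u/v)$, and let $U\subseteq(\mathbb C^*)^2$ be the open set where $t$ and $t\circ\tau$ avoid $0,\pm4$. Then $p\mapsto(p,\tau(p))$ is a section of the abelian scheme over $U$ with fibers $\mathcal E_{t(p)}\times\mathcal E_{t(\tau(p))}$. Let $b_1,\dots,b_4$ be its Betti coordinates.

\begin{theorem}\label{surface}
We have
\[
\int_Udb_1\wedge db_2\wedge db_3\wedge db_4\equiv\tfrac14\log2 .
\]
In particular this number is transcendental.
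\end{theorem}

\begin{proof}
Put $\beta=db_1\wedge db_2+db_3\wedge db_4$, so that the integral is $\frac12\int_U\beta^2$. The map $\tau$ sends each axial generator of the fan to a diagonal one, and each diagonal generator to twice an axial one. So it extends to a finite morphism $Y\to Y$ that permutes the eight torus-fixed points. Blow up $Y$ outside $U$, and away from these points, until $D=X-U$ has normal crossings and the identity and $\tau$ give morphisms $f_1,f_2:X\to\mathcal E$.

The N\'eron function defines a metric, of curvature $db_1\wedge db_2$, on the line bundle of the zero section over the smooth fibers of $\mathcal E$. On the Tate curve $\mathbb C^*/q^{\mathbb Z}$ this function is \cite[VI.3.4]{Si}
\[
-\tfrac12B_2\Bigl(\frac{\log|w|}{\log|q|}\Bigr)\log|q|-\log|1-w|-\sum_{m\geq1}\log\bigl|(1-q^mw)(1-q^m/w)\bigr|,
\]
where $B_2$ is the Bernoulli polynomial. So, up to a rational linear function of the $x_i$ and a bounded term, the weight is zero near a smooth point of a singular fiber, and it is
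\[
\frac{x_2^2}{2n(x_1+x_2)}
\]
near a node of a fiber of type $I_n$. Pull back by $f_1$ and $f_2$, take the tensor product, and twist by a large multiple of $D$. This gives a conical metric with curvature $\beta$.

In Lemma \ref{mass} the terms with $r\leq1$ are rational. A crossing $p$ of $D$ contributes twice the area of $K_p\cap[0,M]^2$. Put $\phi(s)=-j_p(1-s,s)$. The curved part of $\partial K_p$ is traced by $a=\nabla j_p$. It has rational endpoints, and along it $a_1\,da_2-a_2\,da_1=\phi\phi''ds$. Hence $p$ contributes $\int_0^1\phi\phi''ds$ modulo $\Q$.

Write $\phi=\phi_1+\phi_2$, according to the two maps. Each $\phi_i$ is a quadratic polynomial over a polynomial of degree at most one. So $\phi_i\phi_i''$ has no residues, and its integral is rational. After an integration by parts, the contribution of $p$ is $2\int_0^1\phi_1''\phi_2\,ds$ modulo $\Q$. This is rational unless both $f_1(p)$ and $f_2(p)$ are nodes. Since $\tau(\pm1,\pm1)$ is never a node, only the eight torus-fixed points remain. At each of them $\tau$ acts by $(x_1,x_2)\mapsto(x_1,2x_2)$, up to bounded terms. So, up to rational linear functions,
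\[
\phi_1=\frac{s^2}{16},\qquad\phi_2=\frac{s^2}{4(1+s)} .
\]
Therefore
\[
\int_U\beta^2\equiv8\cdot2\int_0^1\frac{s^2\,ds}{32(1+s)}\equiv\tfrac12\log2 .
\]
The last assertion follows from the Hermite--Lindemann theorem.
\end{proof}

\end{document}
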